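# The Wyner–Ziv rate–distortion–perception function is uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hamdi, Wagner and Gündüz left open the optimal trade-off for lossy compression with decoder side information, perfect realism and limited common randomness. We prove that no algorithm can approximate this trade-off, even for finite memoryless sources. Hence it has no single-letter characterization, and their inner bound is not tight in general. The same argument applies to a classical problem without realism: the Heegard–Berger rate–distortion function with three decoders is uncomputable. The main step is a rigidity theorem showing that every good code for a certain source hides a system of permutations of the time indices.

## 1. Introduction

### 1.1 The problems and previous results

Let $(X_t,Z_t)$ be i.i.d. with law $p$ on a finite set $\mathcal X\times\mathcal Z$. In an $(n,R,R_c)$ code, the terminals share an independent uniform variable $J$ with at most $2^{nR_c}$ values. The encoder maps $(X^n,J)$ to a message $M$ with at most $2^{nR}$ values. The decoder maps $(M,J,Z^n)$ to $Y^n\in\mathcal X^n$. Both may randomize privately. The code has *perfect realism* if $Y^n\sim p_X^{\otimes n}$. For a distortion measure $d$, put
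$$\Delta(R,R_c)=\lim_{\varepsilon\downarrow0}\ \inf\ \frac1n\sum_t \mathbb E\,d(X_t,Y_t),$$
where the infimum is over all $n$ and all $(n,R+\varepsilon,R_c+\varepsilon)$ codes with perfect realism.

The problem has a single-letter solution if either realism [2] or side information [3, 4] is removed. Hamdi, Wagner and Gündüz [1] solved the variants in which the encoder also sees $Z^n$, or realism is imposed on the pair $(Y^n,Z^n)$. For the problem above they proved an inner bound [1, Theorem 14]: $\Delta(R,R_c)\le\mathbb E\,d(X,Y)$ whenever $Z-X-W$ and $X-(Z,W)-Y$ are Markov chains, $Y\sim p_X$, and
$$R\ge I(X;W)-I(Z;W),\qquad R+R_c\ge I(Y;W)-I(Z;W).\tag{1}$$
They showed that it is tight when $R_c$ is unrestricted, and when $X$ and $Z$ are independent given a common part. They left the general case open.

In the Heegard–Berger problem [5], one message is sent to several decoders, each with its own side information and distortion measure. There is no realism constraint. Let $R_{\rm HB}(D_1,D_2,\dots)$ be the infimum of the rates at which the distortions $D_j+\varepsilon$ can be met for every $\varepsilon>0$. Finding a computable expression for it has been open since 1985. It is known for degraded side information [5] and some other classes [6, 7]. General bounds appear in [8, 9].

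### 1.2 New results

**Theorem 1.** *Fix a rational $R_c\ge0$. From a Turing machine $\mathcal M$ one can compute finite alphabets, a rational law $p$, a distortion measure $d:\mathcal X^2\to\{0,1\}$, and rationals $R,\varepsilon>0$ such that*

- *if $\mathcal M$ halts, then $\Delta(R,R_c)=0$;*
- *otherwise $\Delta(R,R_c)\ge\varepsilon$.*

**Theorem 2.** *From a Turing machine $\mathcal M$ one can compute a finite, rational Heegard–Berger instance with three decoders, and rationals $R_0,D_1$, such that*

- *if $\mathcal M$ halts, then $R_{\rm HB}(D_1,0,0)\le R_0$;*
- *otherwise $R_{\rm HB}(D_1,0,0)\ge R_0+2$.*

By a *single-letter characterization* we mean a description of the closed achievable region, computable from the instance, of the following form. A point is in the region exactly when some law on a specified finite set satisfies finitely many non-strict inequalities between computable continuous functions of the law and the point. This allows any number of auxiliary variables with computable cardinality bounds, together with Markov chains, information quantities and expectations.

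**Corollary 3.** *Neither problem admits an approximation algorithm, an algorithm producing converse bounds that converge on every instance, or a single-letter characterization. For every fixed rational $R_c\ge 0$, the bound (1) is loose on some finite instance. This remains true if (1) is applied to blocks of any length computable from the instance.*

*Proof.* Either kind of algorithm would certify in finite time that a non-halting machine does not halt, which is impossible. A single-letter characterization would do the same. Indeed, the minimum over laws of the largest constraint violation is a computable real number. By compactness, it is positive exactly outside the region. Finally, by Carathéodory's theorem, (1) needs at most $2|\mathcal X|+2$ values of $W$. So (1) and its block versions have the form above. ∎

Earlier undecidability results concern exact solvability of network coding and exact membership in entropy regions [10–12]. They use an unbounded number of variables and do not rule out approximation. Capacity is known to be inapproximable for channels with memory [13]. Counterexamples such as the recent one to Marton's bound [14] refute one formula at a time. To our knowledge, Theorems 1 and 2 are the first inapproximability results for finite memoryless Shannon problems with a fixed number of terminals.

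### 1.3 Outline

Our decoder sees a random sample of one family of packets and must output a random sample of another. The encoder can help by pairing each wanted packet with an observable one, possibly at a different time, and sending their XOR. Short strings inside the packets are wired so that the pairing saves rate whenever it closes certain cycles.

Proposition 7 shows that no code does substantially better than such a pairing. The optimal rate therefore measures how well finite permutations can satisfy local constraints. That quantity is uncomputable by the work of Bowen, Chapman, Lubotzky and Vidick [15, 16], which builds on $\mathrm{MIP}^*=\mathrm{RE}$ [17].

Beyond textbook facts, we use only their theorem, the bound (1), and Slepian–Wolf coding for several decoders. Logarithms are binary, and $h_2$ is the binary entropy function.

## 2. From machines to cycles

Let $S$ be a finite set, $K$ a finite set of nonempty words over $S\cup S^{-1}$, and $\mathcal P$ a family of subsets of $K$. An *action* assigns to each $s\in S$ a permutation of a common nonempty finite set. Words act from left to right. The *pattern* of a point is the set of words in $K$ that fix it. The point is *accepted* if its pattern is in $\mathcal P$.

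**Theorem A** ([15, Theorems 7.3 and 7.4], [16]). *From $\mathcal M$ one can compute $(S,K,\mathcal P)$ and a rational $\delta_0\in(0,1)$ with the following properties. If $\mathcal M$ halts, there are actions whose accepted fraction is arbitrarily close to $1$. Otherwise every action has accepted fraction at most $1-\delta_0$.*

In [15] this is stated for the sofic value of a subgroup test. To obtain our form, let $K$ collect the words of all challenges, and let $\mathcal P$ consist of the patterns that pass every challenge of positive probability.

A *circuit system* has a finite set $\mathcal T$ of types, a finite set $\Gamma$ of letters, and a finite set $\mathcal A$ of slots. The slots are partitioned into cyclically ordered *circuits*. Each slot $a$ has a successor $a^+$ in its circuit, a letter $g(a)\in\Gamma$, and a set $\mathcal T_a\subseteq\mathcal T$ of permitted types.

Give the *sites* $t\in[n]$ independent uniform types $T_t$. An *index* $(t,a)\in\mathcal I=[n]\times\mathcal A$ is *live* if $T_t\in\mathcal T_a$, and *dead* otherwise. Maps $\rho_g:[n]\to[n]$, for $g\in\Gamma$, define a map on $\mathcal I$ by
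$$\Psi(t,a)=(\rho_{g(a)}(t),a^+).$$
Let $\mathrm{cyc}(T,\rho)$ be the number of cycles of $\Psi$ whose indices are all live.

**Lemma 4.** *From $\mathcal M$ one can compute a circuit system and rationals $\theta>0$, $\delta\in(0,1)$ such that:*

*(a) If $\mathcal M$ halts, then for some $n$ there are permutations $\rho_g$, depending on $T$, with $\mathbb E\,\mathrm{cyc}(T,\rho)\ge(\theta+\delta)n$.*

*(b) Otherwise, $\mathbb E\max_\rho\mathrm{cyc}(T,\rho)\le(\theta-\delta)n$ for every $n$. The maximum is over arbitrary maps.*

*Proof.* A *label* is a pair $(c,j)$ with $c\in\mathcal P$ and *colour* $j\in[2|K|+1]$. The types are the labels and one more type $*$. Sites of type $*$ are *base sites*. Let $\Gamma=S\cup S^{-1}\cup\{\diamond\}$.

A word over $S\cup S^{-1}$ stands for a sequence of slots carrying its letters, each permitting only $*$. For a set $\mathcal L$ of labels, $\langle\mathcal L\rangle$ stands for two slots with letter $\diamond$. The first permits only $*$, and the second permits $\mathcal L$. The circuits are:

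1. $\langle\text{all labels}\rangle$;
2. $ss^{-1}$, for each $s\in S$;
3. for each label $(c,j)$ and each $w\in K$, the circuit $\langle\{(c,j)\}\rangle\,w$ if $w\in c$, and the circuit $\langle\{(c,j)\}\rangle\,w\,\langle\text{labels of colour}\ne j\rangle\,w^{-1}$ if $w\notin c$.

A *start* is an index $(t,a)$ such that $t$ is a base site and $a$ is the first slot of a circuit. For circuits of the third kind, we also require the circuit to belong to the label $T_{\rho_\diamond(t)}$. A base site has at most $\sigma=1+|S|+|K|$ starts. A start is *closed* if it lies on a live cycle that traverses its circuit exactly once. A base site is *sound* if it has $\sigma$ closed starts.

Each live cycle contains either one closed start or at least two starts. If there are $n_*$ base sites, of which $u$ are unsound, then
$$\mathrm{cyc}\le\tfrac12(\#\text{starts}+\#\text{closed starts})\le\sigma n_*-u/2.\tag{2}$$
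Put $k=|\mathcal T|$, $b=1+\sum_{w\in K}|w|$, $\delta=\delta_0/(6bk)$ and $\theta=\sigma/k-2\delta$.

(b) By the circuits $ss^{-1}$, the map $\rho_s$ sends sound sites injectively to base sites, and $\rho_{s^{-1}}$ undoes it there. Extend this injection to a permutation $\pi_s$ of the base sites. Call a base site $t$ *clean* if $t$ and all sites on its $\pi$-walks along words of $K$ are sound. These walks then agree with the $\rho$-walks. Each prefix of a word acts as a permutation, so at most $bu$ base sites are not clean.

Let $t$ be clean. By the first circuit, $T_{\rho_\diamond(t)}$ is a label $(c,j)$, and $\rho_\diamond^2(t)=t$. The circuits of the third kind show that each $w\in c$ fixes $t$. They also show that each $w\in K\setminus c$ takes $t$ to a site $t'$ for which $T_{\rho_\diamond(t')}$ has colour different from $j$, so $t'\ne t$. Thus $t$ has pattern $c$ and is accepted.

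Theorem A now gives $bu\ge\delta_0n_*$. Since $\mathbb En_*=n/k$, (2) gives $\mathbb E\max\mathrm{cyc}\le(\sigma/k-3\delta)n$.

(a) Take an action on a set $\Omega$ with accepted fraction at least $1-\epsilon$. The graph joining each point to its other images under $K$ has degree at most $2|K|$. Colour it properly. Label each point by its pattern and colour, using any pattern in $\mathcal P$ for rejected points.

Let $n'$ be the smallest number of sites of any one type, so $\mathbb En'=n/k-o(n)$. Place $\lfloor n'/|\Omega|\rfloor$ disjoint copies of the action on base sites. Let $\rho_\diamond$ swap each used base site with a distinct site whose type is its label. Let all maps be the identity elsewhere. Every copy of an accepted point is sound, so $\mathbb E\,\mathrm{cyc}\ge\sigma(1-\epsilon)(n/k-o(n))$. Take $\epsilon$ small and $n$ large. ∎

## 3. Sets that are nearly closed under crossover

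Let $\xi,\xi'$ be independent samples from a finite product probability space. Their *crossover* $\xi''$ takes each coordinate from $\xi$ or $\xi'$ according to an independent fair coin.

**Lemma 5.** *There is an absolute constant $C$ with the following property. Suppose every atom of every factor has probability at least $\eta$. If $F$ takes values in $[0,1]$, $\mathbb EF\ge\frac12$, and*
$$\mathbb E\big[F(\xi)F(\xi')(1-F(\xi''))\big]\le\gamma,$$
*then some product set $\mathcal B$ satisfies $\mathbb E|F-1_{\mathcal B}|\le C\gamma^{1/4}/\eta$.*

*Proof.* We use the product test of Harrow and Montanaro [18], and recall its analysis by Soleimanifar and Wright [19]. Let $\psi$ be a unit vector in a tensor product of Euclidean spaces. Let $\alpha(\psi)$ be its largest inner product with a unit product vector. On two copies of the space, let $\Pi$ be the orthogonal projection $\bigotimes_i\frac12(\mathrm{Id}+\mathrm{swap}_i)$. Then
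$$\|\Pi(\psi\otimes\psi)\|^2\le(2+\alpha(\psi)^4)/3.\tag{3}$$
This is trivial for one factor. In general, take a Schmidt decomposition $\psi=\sum_i\sqrt{\lambda_i}\,u_i\otimes v_i$ across the first factor, with $\lambda_1$ largest. Symmetrizing that factor and using induction bounds the left side by
$$\lambda_1^2\,\frac{2+\alpha(v_1)^4}{3}+\sum_{i>1}\lambda_i^2+\sum_{i<j}\lambda_i\lambda_j .$$
Now (3) follows from $\alpha(\psi)\ge\sqrt{\lambda_1}\,\alpha(v_1)$, $\sum_{i>1}\lambda_i^2\le\sum_{i<j}\lambda_i\lambda_j$ and $\sum_i\lambda_i=1$.

We may assume that $\gamma^{1/4}/\eta$ is small. Put $\mu=\mathbb EF$ and $v=\mathbb EF^2$. Let $\alpha=\langle F,\Phi\rangle$ be maximal over unit product functions $\Phi$ in $L^2$. We can take $\Phi\ge0$, and $\alpha^2\le v\le\mu$. If $\xi'''$ is the complementary crossover, then (3) gives
$$\mu^2-2\gamma\le\mathbb E[F(\xi)F(\xi')F(\xi'')F(\xi''')]=\|\Pi(F\otimes F)\|^2\le(2v^2+\alpha^4)/3.$$
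Hence $\mu-12\gamma\le\alpha^2\le v\le\mu$. The product function $G=\alpha\Phi$ satisfies $\|F-G\|_2^2=v-\alpha^2\le12\gamma$. It follows that $\mathbb EG$, $\mathbb EG^{3/2}$ and $\mathbb EG^2$ all equal $\mu+O(\sqrt\gamma)$.

The ratio $r(G)=(\mathbb EG^{3/2})^2/(\mathbb EG\,\mathbb EG^2)$ is at most $1$ and is multiplicative over the factors $\phi_i$ of $G$. Therefore $\sum_i(1-r(\phi_i))=O(\sqrt\gamma)$. Scale each factor so that $\max\phi_i=1$, and let $\mathcal B_i=\{\phi_i\ge\frac12\}$. With $\phi_i'$ an independent copy,
$$1-r(\phi_i)\ge\tfrac12\mathbb E\big[\phi_i\phi_i'(\sqrt{\phi_i}-\sqrt{\phi_i'})^2\big]\ge\tfrac\eta2\mathbb E\big[\phi_i(1-\sqrt{\phi_i})^2\big]\ge\tfrac\eta{16}\|\phi_i-1_{\mathcal B_i}\|_2^2 .$$
Since $\|\phi_i\|_2^2\ge\eta$, the squared sines of the angles between $\phi_i$ and $1_{\mathcal B_i}$ sum to $O(\sqrt\gamma/\eta^2)$. Cosines multiply under tensor products. So for $\mathcal B=\prod_i\mathcal B_i$ and some constant $c$, which we may take in $[0,1]$,
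$$e:=\|F-c1_{\mathcal B}\|_2=O(\gamma^{1/4}/\eta).$$
Finally, $c\ge\frac12-e$ and $c(1-c)\mathbb P(\mathcal B)\le\mathbb E[F(1-F)]+e\le12\gamma+e$. Thus replacing $c$ by $1$ costs $O(\gamma+e)$ in $L^1$. ∎

## 4. The source and its rigidity

### 4.1 Construction

Fix the system of Lemma 4 and number its slots $1,\dots,m$. Put
$$\eta=\frac{\delta}{32m^2},\qquad\eta_a=\eta\Big(1+\frac a{3m}\Big),\qquad\bar\eta=\sum_a\eta_a .$$
Then $(m+1)\bar\eta\le\delta/8$. Integers $L\ge N\ge3$ will be chosen below. From now on, variables without a time subscript denote blocks of length $n$. An index is written $\beta=(t,a)$.

The source is $X=(T,A,B,V)$. Given $T$, the following variables are independent:

- $A_\beta$ and $B_\beta$ are uniform $L$-bit strings;
- $V_\beta$ is a uniform $N$-bit string if $\beta$ is live, and is $0$ if $\beta$ is dead.

Define the packets
$$P_{t,a}=(B_{t,a},V_{t,a^+}),\qquad Q_{t,a}=(A_{t,a},V_{t,a}).$$

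A *selection* chooses, for each $(t,g)\in[n]\times\Gamma$, either one slot with letter $g$ or the blank $\bot$. We identify it with the set of indices $(t,a)$ it chooses. The random selection $\omega$ has independent coordinates, is independent of $X$, and contains $(t,a)$ with probability $\eta_a$. The side information is
$$Z=(T,\omega,P_\omega),\qquad\text{where } P_\omega=(P_\beta)_{\beta\in\omega}.$$
The pairs $(X_t,Z_t)$ are i.i.d. with a rational law. Put
$$H_0=L\sum_a(1-\eta_a)+N\theta,\qquad R_0=H(X_1|Z_1)-H_0.$$
With $\nu_a=|\mathcal T_a|/|\mathcal T|$, we have $R_0=mL+N\big(\sum_a(1-\eta_a)\nu_{a^+}-\theta\big)$, which is rational.

**Lemma 6.** *If $\mathcal M$ halts, then for some $n$ there is a function $W$ of $X$ such that:*

*(a) $H(W|T,A,V)=H(W|T,B,V)\le H(W|Z)\le nR_0$.*

*(b) There is a selection $\hat\omega$, distributed as $\omega$ and independent of $X$, such that $Z$ and $(T,\hat\omega,Q_{\hat\omega})$ determine each other given $W$.*

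*Proof.* Take the permutations of Lemma 4(a). Let $W$ consist of $T$ and all the differences $Q_{t,a}\oplus P_{\rho_{g(a)}(t),a}$. Setting $\hat\omega_{t,g}=\omega_{\rho_g(t),g}$ gives (b).

Given $W$, the array $B$ is uniform and determines $A$. Independently, $V$ is uniform subject to prescribed values of $V_\beta\oplus V_{\Psi(\beta)}$ and to vanishing at dead indices. So $V$ has $N$ free bits per live cycle. The packets in $Z$ meet at most $|\omega|$ cycles. Therefore
$$H(X|Z,W)\ge nL\sum_a(1-\eta_a)+Nn(\theta+\delta-\bar\eta)\ge nH_0,$$
which gives $H(W|Z)\le nR_0$. Both $H(W|T,A,V)$ and $H(W|T,B,V)$ equal $nmL$. The latter is at most $H(W|Z)$, because $Z$ is a function of $(T,B,V)$ and the independent $\omega$. ∎

### 4.2 Rigidity

Consider a randomized decoder that outputs a selection $\hat\omega$ and a guess of $Q_\beta$ for each $\beta\in\hat\omega$. It *delivers* $\beta$ if $\beta\in\hat\omega$ and the guess is correct.

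**Proposition 7.** *From $\mathcal M$ one can compute $N$ and $L_0$ such that the following holds for all $L\ge L_0$ and all $n$. Let $W$ be a finite random variable that determines $T$, with $(X,W)$ independent of $\omega$. Suppose that $W$ and a decoder with input $(W,Z)$ satisfy*

- **(H1)** $H(X|Z,W)\ge n(H_0-2)$;
- **(H2)** $H(A|B,V,W)\le n$ and $H(B|A,V,W)\le n$;
- **(H3)** $\sum_{t,a}\eta_a\,\mathbb P\big((t,a)\text{ is delivered}\big)\ge n\big(\sum_a\eta_a^2-1/L\big)$.

*Then $\mathcal M$ halts.*

We will use the following consequence of the chain rule, also in conditional form. Order $\mathcal I$ arbitrarily. If a random set $E\subseteq\mathcal I$ is independent of an array $(G_\beta)$, then
$$H(G_E|E)\ge\sum_\beta\mathbb P(\beta\in E)\,H(G_\beta|G_{<\beta}).\tag{4}$$

*Proof.* Choose the following constants in order, with $\ell,r,N,L_0$ integers and $\zeta,\gamma$ positive rationals:

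- $\ell\ge8m/\delta$, and $r$ with $m(1-\eta)^r\le\delta/8$;
- $\zeta<\eta^2/2$ with $(1+mr)\zeta\le\delta/8$;
- $\gamma\le\zeta$ with $C\gamma^{1/4}/\eta\le\zeta$;
- $N\ge3$ with $3+m\log(\ell(r+1))<N\delta/2$;
- $L_0\ge N$ with $52m\sqrt{N/L_0}\le\zeta\gamma^2$.

Write $\kappa=N/L$. A *run* at a selection $\xi$ applies the decoder to $W$ and $(T,\xi,P_\xi)$, using a fresh random seed. For fixed $(X,W)$, let $f_\beta(\xi)$ be the probability that the run delivers $\beta$. Let $\mu_\beta$ be the mean of $f_\beta$ under the law of $\omega$. Both $f_\beta$ and $\mu_\beta$ depend on $(X,W)$.

**Step 1: $A$ and $B$ are each nearly uniform given $W$.** By (H1), (H2) and $H(V)\le mnN$,
$$H(B|Z,W)\ge nL\sum_a(1-\eta_a)-2mnN.$$
By (4), $H(B|Z,W)\le\sum_\beta(1-\eta_a)H(B_\beta|B_{<\beta},W)$. Each of these entropies is at most $L$, and $1-\eta_a\ge\frac12$. Hence $H(B|W)\ge mn(L-4N)$. By (H2) again,
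$$H(A|W)\ge H(B|W)-H(V)-n\ge mn(L-6N).$$

**Step 2: a crossover delivers little that is new.** Let $\xi,\xi'$ be independent copies of $\omega$, independent of $(X,W)$, and let $\xi''$ be their crossover. Let $D,D',D''$ be the sets delivered by runs at these three selections.

Let $W'$ consist of $W$, $V$, the three selections, the three seeds, and $D,D',D''$. The selections and seeds are independent of $(X,W)$. The array $V$ and the three sets have entropy at most $mn(N+3)$. So $H(A|W')$ and $H(B|W')$ are both at least $mn(L-8N)$. For every set $E$ determined by $W'$, it follows that
$$L\,\mathbb E|E|-8mnN\le H(A_E|W')\le L\,\mathbb E|E|,$$
and the same holds for $B$.

Given $W'$, the array $A_{D\cup D'\cup D''}$ is a function of $B_{\xi\cup\xi'}$, because $\xi''\subseteq\xi\cup\xi'$. Also, $A_{D\cap D'}$ is a function of each of $B_\xi$ and $B_{\xi'}$, so its conditional entropy is at most $I(B_\xi;B_{\xi'}|W')$. These two facts give
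$$\mathbb E|D\cup D'\cup D''|\le\mathbb E|\xi\cup\xi'|+8mn\kappa,\qquad \mathbb E|D\cap D'|\le\mathbb E|\xi\cap\xi'|+16mn\kappa.\tag{5}$$

The second inequality says that $\sum_\beta\mathbb E\mu_\beta^2\le n\sum_a\eta_a^2+16mn\kappa$. Together with (H3), it yields
$$\sum_\beta\mathbb E(\mu_\beta-\eta_a)^2\le18mn\kappa.\tag{6}$$
By Cauchy–Schwarz, $\mathbb E|D|\ge\mathbb E|\xi|-5mn\sqrt\kappa$. Inclusion–exclusion and (5) then give
$$\sum_\beta\mathbb E\gamma_\beta=\mathbb E|D''\setminus(D\cup D')|\le34mn\sqrt\kappa,\tag{7}$$
where $\gamma_\beta=\mathbb E\big[(1-f_\beta(\xi))(1-f_\beta(\xi'))f_\beta(\xi'')\mid X,W\big]$.

**Step 3: most deliveries are triggered by a single packet.** Call $\beta$ *good* if $\gamma_\beta\le\gamma$ and $|\mu_\beta-\eta_a|\le\gamma$. By (6), (7) and Markov's inequality, the expected number of indices that are not good is at most $\zeta n$.

Fix $(X,W)$ and a good $\beta=(t,a)$. Lemma 5, applied to $1-f_\beta$, gives a product set $\mathcal B$ with $\mathbb E_\xi|f_\beta-1_{\mathcal B^c}|\le\zeta$. Thus
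$$|\mathbb P(\mathcal B^c)-\eta_a|\le2\zeta<\eta^2\le\eta/(3m).$$
The factors of $\mathcal B$ must omit some atom. They cannot omit a blank, whose probability is at least $\frac12$. They cannot omit two atoms in total, since then $\mathbb P(\mathcal B^c)\ge2\eta-\eta^2$, whereas $\eta_a\le4\eta/3$. So they omit exactly one slot at one site. The slot probabilities differ by at least $\eta/(3m)$, so that slot is $a$. Hence there is a site $t'$ with
$$\mathbb E_\xi\big|f_\beta(\xi)-1\{(t',a)\in\xi\}\big|\le\zeta.\tag{8}$$

Now let $(t,a)$ and $(t,a')$ be distinct good indices with $g(a)=g(a')$. No run delivers both, so $f_{t,a}+f_{t,a'}\le1$. Their two events in (8) therefore intersect with probability at most $2\zeta<\eta^2$. Events at different sites would be independent and would intersect with probability at least $\eta^2$. So the two sites coincide.

We can therefore define maps $\rho_g$, depending on $(X,W)$, such that (8) holds with $t'=\rho_{g(a)}(t)$ for every good index. Let $\Psi$ and $\mathrm{cyc}$ refer to these maps.

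**Step 4: only live cycles carry much entropy.** We claim that
$$H(V|B,W)\le N\big(\mathbb E\,\mathrm{cyc}+\delta n/2\big)+mn\log(\ell(r+1)).\tag{9}$$

Choose a root on each cycle of $\Psi$, taking a dead index whenever there is one. The *depth* of an index is the number of $\Psi$-steps needed to reach a root. Mark the roots, and also mark a residue class of depths modulo $\ell$ containing at most $mn/\ell$ indices. The *level* of an index is the number of steps needed to reach a marked index. All levels are less than $\ell$.

Draw a fresh copy $\xi^0$ of $\omega$. For each $j=1,\dots,\ell-1$, make $r$ runs, called round $j$. Define
$$O_{t,g}=\{\bot\}\cup\{a:\ g(a)=g,\ (t,a^+)\text{ has level}<j\}.$$
To form a selection for round $j$, start from $\xi^0$. Independently resample each coordinate whose value lies in $O_{t,g}$, using its law conditioned on $O_{t,g}$. Given $(X,W)$, the resulting selection has exactly the law of $\omega$. All resampling is done with seeds independent of $(X,W)$.

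Let $\beta=(t,a)$ be good and of level $j\ge1$, and put $t'=\rho_{g(a)}(t)$. Then $(t',a^+)$ has level $j-1$, so $a\in O_{t',g(a)}$ in round $j$. With probability at least $1-\bar\eta$, the coordinate $\xi^0_{t',g(a)}$ is blank. In that case each run of the round independently selects $(t',a)$ with probability at least $\eta$. By (8), the probability that no run of round $j$ delivers $\beta$ is at most
$$\bar\eta+(1-\eta)^r+r\zeta.$$

We now describe $V$ to an observer who knows $B$, $W$, $\xi^0$ and all the seeds. For each index, give its level and a pointer in $\{0,\dots,r\}$. For an index of level $j\ge1$, the pointer names a run of round $j$ that delivers it, or is $0$ if there is none. This takes $mn\log(\ell(r+1))$ bits. Then give explicitly the $N$-bit values of $V$:

- at live marked indices;
- in the packets selected by $\xi^0$;
- at indices of positive level with pointer $0$.

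The observer recovers $V$ level by level. Every packet used in round $j$ is either selected by $\xi^0$ or contains a value of level less than $j$. So the observer can perform those runs and follow the pointers.

The expected number of explicit values is at most
$$\mathbb E\,\mathrm{cyc}+\frac{mn}\ell+n\bar\eta+\zeta n+mn\big(\bar\eta+(1-\eta)^r+r\zeta\big)\le\mathbb E\,\mathrm{cyc}+\frac{\delta n}2.$$
Since $\xi^0$ and the seeds are independent of $(X,W)$, this proves (9).

**Conclusion.** By (H1) and (H2),
$$n(H_0-2)\le H(B|Z)+H(V|B,W)+n.$$
Here $H(B|Z)=nL\sum_a(1-\eta_a)$. By (9) and the choice of $N$, we obtain $\mathbb E\,\mathrm{cyc}>(\theta-\delta)n$. Lemma 4(b) shows that $\mathcal M$ halts. ∎

## 5. Proof of Theorem 2

Use the source $X$ with $L=L_0$.

Decoder 1 has side information $Z$ and outputs a selection together with guesses. Its distortion at site $t$ is $1-\sum_a\eta_a1\{(t,a)\text{ is delivered}\}$. Its target is $D_1=1-\sum_a\eta_a^2$.

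Decoders 2 and 3 have side information $(T,A,V)$ and $(T,B,V)$, respectively. Each must reproduce $X$ with Hamming distortion $0$.

Suppose $\mathcal M$ halts. Slepian–Wolf binning conveys i.i.d. copies of a variable $W$ to several decoders, with vanishing error, at any rate above the largest of its conditional entropies given their side information [20]. Apply this to successive blocks, with $W$ from Lemma 6. Any rate above $R_0$ suffices. Decoders 2 and 3 recover $X$ from the packet differences. Decoder 1 outputs $(\hat\omega,Q_{\hat\omega})$, which has distortion $D_1$. Hence $R_{\rm HB}(D_1,0,0)\le R_0$.

Conversely, suppose $R_{\rm HB}(D_1,0,0)<R_0+2$. For every $\varepsilon>0$ there is a code of rate at most $R_0+2$ that meets the three targets to within $\varepsilon$. Put $W=(M,T)$. Then $H(X|Z,W)\ge H(X|Z)-H(M)$ gives (H1). For small $\varepsilon$, Fano's inequality at decoders 2 and 3 gives (H2), and the distortion of decoder 1 gives (H3). By Proposition 7, $\mathcal M$ halts. ∎

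## 6. Proof of Theorem 1

With a single decoder, the realism constraint has to supply (H2). We set $R+R_c=H(Y_1)-H(Z_1)$, so that realism forces the decoder to pass essentially all the entropy of its input to its output. To make this rate large enough for the code of Lemma 6, we add choice bits to the output. Each bit chooses one of two long source strings, as in oblivious transfer. We will show that the decoder's noise cannot supply these bits.

### 6.1 The instance

Put $c_0=N\sum_a\eta_a(\nu_a-\nu_{a^+})$. Choose $L\ge L_0$ with $R_0>|c_0|$, and let $h=\lceil R_0+R_c-c_0\rceil$.

At each site, add $h$ pairs of uniform $\Lambda$-bit strings, all independent of each other and of $(X,Z)$. Call this array $U$. The integer $\Lambda$ is chosen below. For $s\in\{0,1\}^{nh}$, let $U_s$ consist of the string that $s$ chooses from each pair. Define the sitewise map
$$y(X,U;\hat\omega,s)=(T,\hat\omega,Q_{\hat\omega},s,U_s).$$
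Let $q$ be its one-site law when $\hat\omega$ is distributed as $\omega$, $s$ is uniform, and $\hat\omega$, $s$, $(X,U)$ are independent. Let $\mathcal Y$ be the support of $q$. Then $H(q)-H(Z_1)=c_0+h+h\Lambda$. Set
$$R=H(q)-H(Z_1)-R_c.$$
This number is rational, and
$$h\Lambda+R_0\le R<h\Lambda+R_0+1.\tag{10}$$

The source of Theorem 1 is $\tilde X=(X,U,Y^\circ)$, where $Y^\circ\sim q^{\otimes n}$ is independent of everything else. The side information is $Z$. Write a reconstruction as $\tilde Y=(X^\circ,U^\circ,Y)$. Let $\hat\omega$ and $s$ be the selection and choice bits written in $Y$, and put
$$Y^*=y(X,U;\hat\omega,s).$$
The distortion at site $t$ is $1\{Y_t\ne Y_t^*\}$, which is a function of $(\tilde X_t,\tilde Y_t)$. Perfect realism implies $Y\sim q^{\otimes n}$.

### 6.2 If $\mathcal M$ halts, then $\Delta(R,R_c)=0$

Take $n$, $W$ and $\hat\omega$ from Lemma 6, and let $s$ be uniform and independent. We apply (1) to blocks of length $n$, with auxiliary variable $W^*=(W,s,U_s)$.

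From $(W^*,Z)$ the decoder computes $Y=y(X,U;\hat\omega,s)$. It draws $(X^\circ,U^\circ)$ independently from the law of $(X,U)$. Both Markov conditions hold, $\tilde Y$ has the law of $\tilde X$, and the distortion is zero. By Lemma 6(a) and (10),
$$I(\tilde X;W^*)-I(Z;W^*)=H(W|Z)+nh\Lambda\le nR.$$
Given $W^*$, the variables $Y$ and $Z$ determine each other. Hence
$$I(\tilde Y;W^*)-I(Z;W^*)=H(Y)-H(Z)=n(R+R_c).$$
So (1) gives $\Delta(R,R_c)=0$.

### 6.3 A good code implies that $\mathcal M$ halts

Consider an $(n,R+\varepsilon,R_c+\varepsilon)$ code with perfect realism and distortion at most $\varepsilon$. Define
$$\varphi=h_2(\varepsilon)+\varepsilon\log|\mathcal Y|,\qquad\tau=2\varepsilon+\frac{R_0+2+2H(Z_1)+2h}{h\Lambda},\qquad\chi=2\varepsilon+\varphi+h\,h_2(\tau).$$
None of $R_0,h,H(Z_1)$ depends on $\Lambda$. We can therefore compute first a large $\Lambda$, and then a small rational $\varepsilon>0$, such that
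$$\tau\le\tfrac12,\qquad\varepsilon\le1/L,\qquad\chi+L\sqrt{2|\Gamma|\chi}\le\eta.\tag{11}$$

Put $W_0=(M,J)$ and $W=(W_0,U,T)$. Then $\omega$ is independent of $(X,W)$, and $(X,U)-(Z,W_0)-Y$ is a Markov chain. By Fano's inequality, $H(Y|Y^*)$ and $H(Y^*|Y)$ are at most $\varphi n$. We verify the hypotheses of Proposition 7.

**(H3).** By realism, $\hat\omega$ has the law of $\omega$. A selected index $(t,a)$ is delivered whenever $Y_t=Y_t^*$. Thus (H3) follows from $\bar\eta\le1$ and $\varepsilon\le1/L$.

**(H1).** We have $I(X,U;W_0|Z)\le n(R+\varepsilon)$. Since $Y^*$ reveals half of the strings in $U$, we also have $H(U|Z,W_0)\le H(U|Y)\le n(h\Lambda+\varphi)$. By (10) and (11),
$$H(X|Z,W)=H(X,U|Z,W_0)-H(U|Z,W_0)\ge n(H_0-1-\varepsilon-\varphi)\ge n(H_0-2).$$

**The choice bits are nearly determined by $(W_0,U)$.** Let $Y'$ be a conditionally independent copy of $Y$ given $(W_0,U)$, with choice bits $s'$. Then
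$$I(U;Y,Y'|W_0)\le2I(U;Y|W_0)\le2nH(Z_1).$$
Let $k$ be the Hamming distance between $s$ and $s'$. Together, $Y$ and $Y'$ propose values for $nh+k$ of the $2nh$ strings in $U$. When both propose a value, use that of $Y$. In expectation, at most $2\varepsilon nh$ proposals are wrong. Specifying the correct proposals and all remaining strings gives
$$2nh\Lambda-n(R+\varepsilon)\le H(U|W_0)\le2nH(Z_1)+2nh+\Lambda(nh-\mathbb Ek+2\varepsilon nh).$$
By (10), $\mathbb Ek\le\tau nh$. Consequently
$$H(s|W_0,U)=H(s|W_0,U,s')\le nh\,h_2(\tau).\tag{12}$$

**The entropy forced by realism.** By the definition of $R$,
$$H(Y|W_0)\ge nH(q)-n(R+R_c+2\varepsilon)=H(Z)-2\varepsilon n\ge H(Z|W_0)-2\varepsilon n.$$
Let $G$ be any function of $(X,U)$. Data processing gives $I(G;Y|W_0)\le I(G;Z|W_0)$. Therefore
$$H(Z|W_0,G)\le H(Y|W_0,G)+2\varepsilon n.$$
If $G$ determines $(T,A,V,U)$, then $(G,\hat\omega,s)$ determines $Y^*$. For such $G$, (12) gives
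$$H(Z|W_0,G)\le H(\hat\omega|W_0,G)+\chi n.\tag{13}$$

**(H2) for $B$.** Take $G=(T,A,V,U)$ in (13). The left side equals $H(\omega)+H(B_\omega|\omega,A,V,W)$, and $H(\hat\omega)=H(\omega)$. By (4) and (11),
$$\eta\,H(B|A,V,W)\le H(B_\omega|\omega,A,V,W)\le\chi n\le\eta n.$$

**(H2) for $A$.** Take $G=(X,U)$ in (13). The left side is now $H(\omega)$, so $I(\hat\omega;X,W)\le\chi n$.

Put $G'=(B,V,W)$ and $p_\beta=\mathbb P(\beta\in\hat\omega\mid G')$. The $n|\Gamma|$ coordinates of $\hat\omega$ are independent, so $\sum_{t,g}I(\hat\omega_{t,g};G')\le\chi n$. The Pinsker and Cauchy–Schwarz inequalities give
$$\sum_\beta\mathbb E|p_\beta-\eta_a|\le n\sqrt{2|\Gamma|\chi}.$$

The variable $Z$ is a function of $(G',\omega)$, so $Y$ and $A$ are independent given $G'$. Hence
$$H(A_{\hat\omega}|\hat\omega,G')=H(A_{\hat\omega}|Y,G')\le H(Y^*|Y)\le\varphi n.$$
On the other hand, apply (4) for each value of $G'$. Each entropy in the sum is at most $L$, so
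$$H(A_{\hat\omega}|\hat\omega,G')\ge\eta\,H(A|G')-L\sum_\beta\mathbb E|p_\beta-\eta_a|.$$
Since $\varphi\le\chi$, (11) yields $H(A|B,V,W)\le n$.

All the hypotheses of Proposition 7 hold, so $\mathcal M$ halts. If $\mathcal M$ does not halt, then no such code exists, and $\Delta(R,R_c)\ge\varepsilon$. This completes the proof of Theorem 1. ∎

## 7. Remarks

**Distortions that vanish exactly on the diagonal.** Uncomputability persists for these. Append an independent uniform $k$-bit tag to each source letter, and use $d'(x,y)=1\{x\ne y\}(1+d(x,y))$. By Fano's inequality, a code of rate at most $R+1$ reproduces the tag at an expected fraction of at most $(R+2)/k$ of the sites. The optimal distortion is thus at most $1$ if $\mathcal M$ halts, and at least $1+\varepsilon-2(R+2)/k$ otherwise. Take $k>4(R+2)/\varepsilon$.

**Scope.** The alphabets and distortion measures depend on the machine. The theorems exclude a general solution, but not solutions for special families such as binary or Gaussian sources. The Heegard–Berger problem with two decoders remains open.

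## References

1. Y. Hamdi, A. B. Wagner, D. Gündüz, *Rate-distortion-perception trade-off with strong realism constraints: role of side information and common randomness*, arXiv:2507.14825.
2. A. D. Wyner, J. Ziv, *The rate-distortion function for source coding with side information at the decoder*, IEEE Trans. Inf. Theory, 1976.
3. N. Saldi, T. Linder, S. Yüksel, *Output constrained lossy source coding with limited common randomness*, IEEE Trans. Inf. Theory, 2015.
4. A. B. Wagner, *The rate-distortion-perception tradeoff: the role of common randomness*, arXiv:2202.04147.
5. C. Heegard, T. Berger, *Rate distortion when side information may be absent*, IEEE Trans. Inf. Theory, 1985.
6. S. Watanabe, *The rate-distortion function for product of two sources with side-information at decoders*, arXiv:1105.2864.
7. R. Timo, T. J. Oechtering, M. Wigger, *Source coding problems with conditionally less noisy side information*, arXiv:1212.2396.
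8. R. Timo, T. Chan, A. Grant, *Rate distortion with side-information at many decoders*, arXiv:0901.1705.
9. S. Unal, A. B. Wagner, *LP bounds for rate-distortion with variable side information*, arXiv:1612.03459.
10. C. T. Li, *Undecidability of network coding, conditional information inequalities, and conditional independence implication*, arXiv:2205.11461.
11. L. Kühne, G. Yashfe, *On entropic and almost multilinear representability of matroids*, 2022.
12. G. Yashfe, *On the recognition problem for limits of entropy functions*, arXiv:2509.06302.
13. D. Elkouss, D. Pérez-García, *Memory effects can make the transmission capability of a communication channel uncomputable*, Nature Communications, 2018.
14. M. Huang, Y. Liu, Y. Liu, *Sub-optimality of Marton's inner bound for the two-receiver broadcast channel*, arXiv:2608.19869.
15. L. Bowen, M. Chapman, A. Lubotzky, T. Vidick, *The Aldous–Lyons conjecture I: subgroup tests*, arXiv:2408.00110.
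16. L. Bowen, M. Chapman, T. Vidick, *The Aldous–Lyons conjecture II: undecidability*, arXiv:2501.00173.
17. Z. Ji, A. Natarajan, T. Vidick, J. Wright, H. Yuen, $\mathrm{MIP}^*=\mathrm{RE}$, arXiv:2001.04383.
18. A. W. Harrow, A. Montanaro, *Testing product states, quantum Merlin–Arthur games and tensor optimization*, J. ACM, 2013.
19. M. Soleimanifar, J. Wright, *Testing matrix product states*, SODA 2022.
20. A. Sgarro, *Source coding with side information at several decoders*, IEEE Trans. Inf. Theory, 1977.
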